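# Free abelian quotients of infinite rank for homology cobordism groups of homology cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homology cobordism group of homology cylinders over any compact oriented surface of positive genus surjects onto $\mathbb Z^\infty$. This was previously known only for surfaces with at least two boundary components. The surjection can be chosen to remain surjective on every term of the Johnson filtration. In genus $g\ge2$, the homology of the group has infinite rank in each degree from $1$ to $2g-2$. In genus one, and stably, it has infinite rank in every positive degree. The main invariants count composition factors in the homology of a finite cover, using a representation that no automorphism of the deck group carries to its dual.

## 1. Introduction

Let $\Sigma=\Sigma_{g,n}$ be a compact connected oriented surface of genus $g$ with $n$ boundary components. A *homology cylinder* over $\Sigma$ is a compact oriented 3-manifold $M$ with two embeddings $i_\pm:\Sigma\to\partial M$. Each must induce an isomorphism $H_*(\Sigma)\to H_*(M)$, and together they must identify $\partial M$ with the double $\Sigma\cup_\partial-\Sigma$. We write $\Sigma_\pm=i_\pm(\Sigma)$. Homology is integral unless stated otherwise.

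Stacking makes homology cylinders into a monoid $\mathcal C_{g,n}$. Two homology cylinders $M,N$ are *homology cobordant* if $M\cup_\partial-N$ bounds a compact oriented 4-manifold $W$ with $H_*(W,M)=H_*(W,N)=0$. The quotient of $\mathcal C_{g,n}$ by this relation is a group $\mathcal H_{g,n}$ that contains the mapping class group [GL, CFK]. One may take $W$ to be smooth or topological, and all our results hold in both categories.

Put $\pi=\pi_1\Sigma$, with lower central series $\pi=\gamma_1\pi\supset\gamma_2\pi\supset\cdots$. For $k\geq1$, the term $\mathcal H_{g,n}[k]$ of the *Johnson filtration* consists of those $M$ for which $i_+$ and $i_-$ induce the same isomorphism
$$\pi/\gamma_{k+1}\pi\to\pi_1M/\gamma_{k+1}\pi_1M .$$
The base point is on $\partial\Sigma$ if $n>0$, and equality is up to conjugation if $n=0$. We write $A^\infty$ for the direct sum of countably many copies of $A$.

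### Previous results

Goda and Sakasai [GS] considered the submonoid $\mathcal C^{\rm irr}_{g,1}$ of irreducible homology cylinders. They proved that, for $g\ge1$, its universal group has abelianization of infinite rank. Their homomorphisms come from sutured Floer homology and, as they showed, do not descend to $\mathcal H_{g,1}$. The strongest results I know of for the groups $\mathcal H_{g,n}$ are the following.

* Cha, Friedl and Kim [CFK] proved that the abelianization of $\mathcal H_{g,n}$ has a direct summand $(\mathbb Z/2)^\infty$ if $b_1(\Sigma)>0$, and a direct summand $(\mathbb Z/2)^\infty\oplus\mathbb Z^\infty$ if $n\ge2$. For $n\le1$ their invariant detects only 2-torsion. Sakasai [Sa] showed that the analogous homomorphism on $\mathcal H_{g,1}$ obtained from the Magnus representation is trivial.
* Massuyeau and Sakasai [MS] proved that $H_1(\mathcal H_{g,1};\mathbb Q)\neq0$ for $g\ge1$. Their homomorphisms are finite-type invariants, of degrees $6$ and $10$ for $g=1$ and of degree $12$ for $g\ge2$. Each vanishes on some term of the Johnson filtration. The case $g\ge2$ rests on a computer calculation [MSS].
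* Several subgroups of infinite index were known to have abelianization of infinite rank. Examples are the Torelli subgroup $\mathcal H_{g,1}[1]$ (Morita [Mo]) and the intersection of the Johnson filtration (Song [So]).

To my knowledge, the abelianization of $\mathcal H_{g,1}$ or $\mathcal H_{g,0}$ was not known to have infinite rank for any $g\ge1$.

### New results

**Theorem A.** *For all $g\ge1$ and $n\ge0$ there is an epimorphism*
$$\mathcal H_{g,n}\longrightarrow\mathbb Z^\infty$$
*that vanishes on the mapping class group and is surjective on $\mathcal H_{g,n}[k]$ for every $k\ge1$.*

**Corollary B.**

1. *For $g\ge1$ there is a surjective monoid homomorphism $\mathcal C^{\rm irr}_{g,1}\to\mathbb Z^\infty$ that is invariant under topological homology cobordism.*
2. *If $b_1(\Sigma_{g,n})>0$, the abelianization of $\mathcal H_{g,n}$ has a direct summand $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$.*

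*Proof.* Every class in $\mathcal H_{g,1}$ has an irreducible representative, by Myers [My, Theorem 3.2] (see [GS, §4]). So (1) follows from Theorem A.

For (2), the case $g=0$ is in [CFK]. For $g\ge1$, Theorem A splits the abelianization as $\mathbb Z^\infty\oplus K$. The summand $(\mathbb Z/2)^\infty$ of [CFK] is torsion, so it lies in $K$ and is a summand of $K$. ∎

Part (1) strengthens the main theorem of [GS]. The hypothesis of (2) is sharp in the topological category, where $\mathcal H_{0,0}$ and $\mathcal H_{0,1}$ are trivial by Freedman's theorem (see [CFK, §2]).

The same invariants detect higher homology. Let $\mathcal H_{\infty,1}=\varinjlim_g\mathcal H_{g,1}$.

**Theorem C.** *Let $n\ge0$.*

1. *If $g\ge2$ and $1\le q\le2g-2$, then $H_q(\mathcal H_{g,n})$ has a direct summand $\mathbb Z^\infty$.*
2. *$H_q(\mathcal H_{\infty,1};\mathbb Q)$ is infinite-dimensional for every $q\ge1$.*
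3. *$H_q(\mathcal H_{1,n})$ has a direct summand $\mathbb Z^\infty$ for every $q\ge1$.*

### Method and credits

We start from an idea of [CFK]: a torsion invariant yields integer-valued homomorphisms when it has factors that no symmetry carries to their duals. For the abelian torsion with $n\le1$ this never happens, because $-1\in\mathrm{Sp}(2g,\mathbb Z)$.

We use instead a finite nonabelian cover whose degree is a power of $3$. Its deck group has an irreducible representation that no automorphism carries to its dual. We then realize this representation by surgery on a single knot. The closed torus has no such cover, and is treated with signatures in Section 6.

The use of finite $p$-groups to construct concordance and homology cobordism invariants follows Casson–Gordon [CG], Levine [Le], Cha [Ch] and Cha–Friedl [CF]. Signature defects were applied to subgroups of $\mathcal H_{g,n}$ in [CHH, So]. The group in Section 3 was suggested by the known rigidity of nonsplit metacyclic $p$-groups [Cu]. We verify directly the properties of it that we need.

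## 2. Homomorphisms from a finite cover

For a compact connected manifold $X$, let $\Gamma(X)$ be the largest quotient of $\pi_1X$ that is nilpotent of class at most $3$ and has exponent dividing $81$. It is a finite $3$-group. Let $\widetilde X\to X$ be the corresponding cover, with $\Gamma(X)$ acting on the left.

**Lemma 2.1.** *Let $X\subset Y$ be compact connected manifolds with $H_*(Y,X)=0$.*

(a) *The map $\Gamma(X)\to\Gamma(Y)$ is an isomorphism. Hence the preimage of $X$ in $\widetilde Y$ is $\widetilde X$.*

(b) *If $(Y',X')\to(Y,X)$ is a regular cover whose deck group is a finite $p$-group $Q$, then all $H_i(Y',X')$ are finite.*

*Proof.* By Stallings' theorem [St], a homology equivalence induces isomorphisms on all lower central quotients of fundamental groups. This gives (a).

The module $\mathbb F_pQ$ has a finite filtration whose quotients are the trivial module $\mathbb F_p$. Since $H_*(Y,X;\mathbb F_p)=0$, the coefficient exact sequences give
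$$H_*(Y',X';\mathbb F_p)=H_*(Y,X;\mathbb F_pQ)=0.$$
The groups $H_i(Y',X')$ are finitely generated, so they are finite. ∎

For a homology cylinder $M$, define the finite $\Gamma(M)$-module
$$B(M)=H_1(\widetilde M,\widetilde\Sigma_+).$$
The other homology groups of this pair vanish. Indeed, $H_0=0$ by connectedness. By duality, $H_2$ and $H_3$ are $H^1(\widetilde M,\widetilde\Sigma_-)$ and $H^0(\widetilde M,\widetilde\Sigma_-)$, so they are torsion-free as well as finite.

For a finite $\Gamma$-module $B$, let $B^\vee=\operatorname{Hom}(B,\mathbb Q/\mathbb Z)$, with the action $(hf)(x)=f(h^{-1}x)$.

**Definition.** An *odd weight* is a rule $\nu$ that assigns a rational number $\nu(B)$ to each finite module $B$ over each finite $3$-group $\Gamma$, such that:

* (W1) $\nu(B)$ depends only on the isomorphism class of the pair $(\Gamma,B)$. In particular, twisting the action by an automorphism of $\Gamma$ does not change it.
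* (W2) $\nu$ is additive on short exact sequences.
* (W3) $\nu(B^\vee)=-\nu(B)$.

**Proposition 2.2.** *If $\nu$ is an odd weight, then $M\mapsto\nu(B(M))$ defines a homomorphism $\mathcal H_{g,n}\to\mathbb Q$ that vanishes on the mapping class group.*

*Proof.* For a pair as in Lemma 2.1, put
$$\nu(Y,X)=\sum_i(-1)^{i+1}\nu\big(H_i(\widetilde Y,\widetilde X)\big).$$
By (W1), this does not depend on base points or on how deck groups are identified. We have $\nu(M,\Sigma_+)=\nu(B(M))$. If $X\subset Y\subset Z$ are homology equivalences, then Lemma 2.1(a), the exact sequence of the triple and (W2) give
$$\nu(Z,X)=\nu(Z,Y)+\nu(Y,X).\tag{1}$$
Applying (1) to $\Sigma_+\subset M\subset M\cdot N$ and using excision, we get
$$\nu(B(M\cdot N))=\nu(B(M))+\nu(B(N)).$$

Now let $W$ be a topological homology cobordism between $M$ and $N$. By (1),
$$\nu(W,M)+\nu(B(M))=\nu(W,\Sigma_+)=\nu(W,N)+\nu(B(N)).$$
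The deck group preserves the orientation of $\widetilde W$, and all the relative homology groups are finite. So Poincaré–Lefschetz duality and universal coefficients give equivariant isomorphisms
$$H_i(\widetilde W,\widetilde M)\cong H^{4-i}(\widetilde W,\widetilde N)\cong H_{3-i}(\widetilde W,\widetilde N)^\vee.$$
The integers $i$ and $3-i$ have opposite parity, so (W3) gives $\nu(W,M)=\nu(W,N)$. Hence $\nu(B(M))=\nu(B(N))$.

Finally, $B(M)=0$ if $M$ is a mapping cylinder. ∎

## 3. An odd weight

Let $\mathcal P$ be the set of primes $\ell\equiv1\pmod{27}$. It is infinite by Dirichlet's theorem. For each $\ell\in\mathcal P$, fix $\zeta\in\mathbb F_\ell^\times$ of order $27$, and put $\omega=\zeta^9$.

Let $V=\mathbb F_\ell^9$ have basis $v_0,\dots,v_8$. Define $a,b\in GL(V)$ by
$$av_i=\zeta^{4^i}v_i,\qquad bv_i=v_{i-1}\ \ (1\le i\le8),\qquad bv_0=\zeta^3v_8 .$$
Let $G=G_\ell=\langle a,b\rangle$. The element $a$ has order $27$. Since $4$ has order $9$ modulo $27$, we have
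$$bab^{-1}=a^4,\qquad a^9=b^{27}=\omega\cdot\mathrm{Id}.$$

**Lemma 3.1.**

(a) *$G$ is a nonabelian $3$-group of class $3$ and exponent $81$.*

(b) *$V$ is absolutely irreducible, and none of $a$, $b$, $ab$ fixes a nonzero vector.*

(c) *$G$ is not conjugate in $GL_9(\mathbb F_\ell)$ to its image $G^*$ under the map $h\mapsto h^*=(h^{-1})^T$.*

*Proof.* The relation $bab^{-1}=a^4$ gives $\gamma_{k+1}G=\langle a^{3^k}\rangle$ for $k\ge1$. It also shows that every element has the form $h=a^ib^j$ with $j\geq0$. Put $r=4^j$. The integer
$$1+r+\dots+r^{26}=(1+r+r^2)(1+r^3+r^6)(1+r^9+r^{18})$$
is divisible by $27$. Therefore
$$h^{27}=a^{i(1+r+\dots+r^{26})}b^{27j}=\omega^j\cdot\mathrm{Id}.\tag{2}$$
This proves (a).

The matrix $a$ has nine distinct eigenvalues, and $b$ permutes its eigenlines transitively. So $V$ is absolutely irreducible. Each of $a,b,ab$ has a power equal to $\omega\cdot\mathrm{Id}$. This proves (b).

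Conjugation by $h=a^ib^j$ acts on $[G,G]=\langle a^3\rangle\cong\mathbb Z/9$ by $c\mapsto c^{4^j}$. This is the fourth power map exactly when $j\equiv1\pmod3$. By (2), $G$ has the following property:

> Every element that acts on the commutator subgroup by $c\mapsto c^4$ has $27$th power $\omega\cdot\mathrm{Id}$.

Every conjugate of $G$ has the same property. But $b^*$ acts on $[G^*,G^*]$ by $c\mapsto c^4$, and $(b^*)^{27}=\omega^{-1}\cdot\mathrm{Id}$. This proves (c). ∎

For a homomorphism $\phi:\Gamma\to G$, let $V_\phi$ denote $V$ with the resulting action of $\Gamma$. Call a $\Gamma$-module *$\ell$-positive* if it is isomorphic to $V_\phi$ for some surjective $\phi$. Call it *$\ell$-negative* if it is isomorphic to $V_\phi^\vee$ for some surjective $\phi$.

These modules are simple. No module is both positive and negative, because an isomorphism $V_\phi\cong V_{\phi'}^\vee$ with $\phi,\phi'$ surjective would conjugate $G$ to $G^*$. Counting with multiplicity, set
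$$\nu_\ell(B)=\#\{\ell\text{-positive composition factors of }B\}-\#\{\ell\text{-negative composition factors of }B\}.$$

Property (W1) holds because all surjections $\phi$ are allowed. Property (W2) is the Jordan–Hölder theorem. Property (W3) holds because duality is exact and exchanges positive and negative modules. So Proposition 2.2 gives homomorphisms
$$\Phi_\ell:\mathcal H_{g,n}\to\mathbb Z,\qquad\Phi_\ell(M)=\nu_\ell(B(M))\qquad(\ell\in\mathcal P).$$
Note that $\Phi_\ell(M)=0$ unless $\ell$ divides $|B(M)|$.

## 4. Realization by surgery

In this section, put
$$\Gamma=\Gamma(\Sigma),\qquad R=\ker(\pi\to\Gamma),\qquad H=H_1(\widetilde\Sigma)=R/[R,R].$$
Let $\varepsilon:\mathbb Z\Gamma\to\mathbb Z$ be the augmentation, and let $A\mapsto\bar A$ be the involution induced by $h\mapsto h^{-1}$. Write $A_h$ for the coefficient of $h$ in $A$.

Since $|\Gamma|$ is odd, we can choose a set $\Gamma^+$ with $\Gamma=\{1\}\sqcup\Gamma^+\sqcup(\Gamma^+)^{-1}$. An element $A$ is determined by $\varepsilon(A)$, by $A-\bar A$, and by the coefficients $A_h$ for $h\in\Gamma^+$. The same holds modulo any integer.

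### 4.1. A surgery formula

We use the standard linking numbers in a thickened surface (compare [CT]). Let $F$ be a compact oriented surface, let $I=[0,1]$, and let $L$ be an oriented link in the interior of $F\times I$. Since $H_*(F\times I,F\times1)=0$, we have
$$H_1(F\times I\setminus L,\,F\times1)\cong H_2(F\times I,\,F\times I\setminus L),$$
and this group is free abelian on the meridians of $L$.

For a knot $J$ disjoint from $L$ and a component $K$ of $L$, let $\operatorname{lk}(J,K)$ be the coefficient of the meridian of $K$ in $[J]$. Pushing $J$ up to $F\times1$ shows that this is the signed number of crossings at which $J$ passes under $K$. Comparing the two kinds of crossings gives
$$\operatorname{lk}(J,K)-\operatorname{lk}(K,J)=[J]\cdot[K].\tag{3}$$
The right side is the intersection number on $F$, whose sign convention we fix by this formula.

For $x,y\in H$, put
$$\lambda(x,y)=\sum_{h\in\Gamma}(x\cdot hy)\,h\in\mathbb Z\Gamma.$$
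For $\alpha,\beta\in\mathbb Z\Gamma$ we have
$$\lambda(\alpha x,\beta y)=\alpha\,\lambda(x,y)\,\bar\beta,\qquad\lambda(y,x)=-\overline{\lambda(x,y)}.\tag{4}$$

**Lemma 4.1.** *Let $w\in R\cap\gamma_{k+1}\pi$ have class $u\in H$. Suppose that $A\in\mathbb Z\Gamma$ satisfies*
$$\varepsilon(A)=1,\qquad A-\bar A=\lambda(u,u).\tag{5}$$
*Then surgery on some framed knot in $\Sigma\times I$ gives a homology cylinder $M\in\mathcal H_{g,n}[k]$ with $B(M)\cong\mathbb Z\Gamma/\mathbb Z\Gamma A$.*

*Proof.* **Choice of the knot.** Take a framed knot $K$ representing $w$, with framing curve $K'$. Its preimage in $\widetilde\Sigma\times I$ is a link $\bigsqcup_{h\in\Gamma}hK_0$ with $[K_0]=u$. Let $K_0'$ be the lift of $K'$ parallel to $K_0$, and put
$$A(K)=\sum_h\operatorname{lk}(K_0',hK_0)\,h.$$
For $h\ne1$ we have
$$A(K)_h=\operatorname{lk}(K_0,hK_0),\qquad A(K)_{h^{-1}}=\operatorname{lk}(hK_0,K_0).$$
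So (3) gives $A(K)-\overline{A(K)}=\lambda(u,u)$.

Given $h\in\Gamma^+$, choose a generic arc from $K_0$ to $hK_0$ and project it to $\Sigma\times I$. Push a finger of $K$ along this arc and through the strand of $K$ at the far end. This is a crossing change, and we can choose its sign by half-twisting the finger.

In the cover, $tK_0$ passes once through $thK_0$ for each $t\in\Gamma$. Only $t=1$ and $t=h^{-1}$ involve $K_0$. Since $h\neq h^{-1}$, the move changes $A(K)_h$ by $\pm1$ and leaves the other coefficients indexed by $\Gamma^+$ unchanged. It does not change $u$ or the homotopy class of $K$.

A change of framing changes $A(K)_1$ by any prescribed integer. We can therefore arrange that $A(K)=A$.

**The surgered manifold.** Let $M$ be the result of surgery on $K$. Projecting from the cover gives $\operatorname{lk}(K',K)=\varepsilon(A)=1$, so $H_1(M,\Sigma_+)=0$.

The groups $H_0$ and $H_3$ of this pair vanish, and $H_2(M,\Sigma_+)\cong H^1(M,\Sigma_-)$ is free. The pair has Euler characteristic zero, so $H_2(M,\Sigma_+)=0$ too. By duality $H_*(M,\Sigma_-)=0$. Thus $M$ is a homology cylinder.

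The map from the fundamental group of the exterior of $K$ to $\pi/\gamma_{k+1}\pi$ kills $K'$, so it extends over $M$. Its composites with $i_+$ and $i_-$ are both the natural projection. Hence $M\in\mathcal H_{g,n}[k]$.

Likewise, the map to $\Gamma$ extends over $M$, and it identifies $\Gamma(M)$ with $\Gamma$ by Lemma 2.1(a). So $\widetilde M$ is obtained by surgery on $\bigsqcup hK_0$.

The first homology of the exterior of this link, relative to $\widetilde\Sigma\times1$, is the free $\mathbb Z\Gamma$-module on the meridian $\mu$ of $K_0$. The surgery kills the classes $[hK_0']=hA\mu$. Hence $B(M)\cong\mathbb Z\Gamma/\mathbb Z\Gamma A$. ∎

### 4.2. Solving the equations

Let $\widehat F$ be the closed surface obtained by capping the boundary circles of $\widetilde\Sigma$ with discs. The action of $\Gamma$ extends to $\widehat F$.

**Lemma 4.2.** *If $2g-2+n>0$ and $\ell\in\mathcal P$, then $H_1(\widehat F;\mathbb F_\ell)$ has an $\ell$-positive composition factor.*

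*Proof.* This is the Chevalley–Weil count. The group $\pi$ surjects onto a free group of rank two, hence onto $G$. By Lemma 3.1(a), every surjection $\phi:\pi\to G$ factors through $\Gamma$.

Let $d_1,\dots,d_n\in\pi$ represent the boundary circles. Lift a cell structure from $\Sigma$. Then $\widehat F$ has one free orbit of cells for each cell of $\Sigma$, and one orbit $\Gamma/\langle d_i\rangle$ of discs for each $i$.

Apply the exact functor $\operatorname{Hom}_\Gamma(-,V_\phi)$ to the cellular chain complex over $\mathbb F_\ell$. The trivial modules $H_0$ and $H_2$ contribute nothing, so Euler characteristics give
$$\dim\operatorname{Hom}_\Gamma\big(H_1(\widehat F;\mathbb F_\ell),V_\phi\big)=9(2g-2)+\sum_{i=1}^n\big(9-\dim V^{\phi(d_i)}\big).$$

If $g\ge2$, this is positive. If $g=1$, some $\phi(d_i)$ is nontrivial because $G$ is nonabelian, so it is again positive. If $g=0$, choose $\phi$ sending $d_1,\dots,d_n$ to $a,b,(ab)^{-1},1,\dots,1$. By Lemma 3.1(b), the right side is then $9$. ∎

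**Proposition 4.3.** *Suppose that $2g-2+n>0$. Let $T\subset\mathcal P$ be finite, let $\ell\in T$, and let $k\ge1$. There is a homology cylinder $M\in\mathcal H_{g,n}[k]$ such that the $\ell$-primary part of $B(M)$ is an $\ell$-positive module, and no other prime in $T$ divides $|B(M)|$.*

*In particular, $(\Phi_\ell)_{\ell\in T}:\mathcal H_{g,n}[k]\to\mathbb Z^T$ is surjective.*

*Proof.* **Step 1: an $\ell$-adic solution.** Let $\mathbb Z_\ell$ be the ring of $\ell$-adic integers. Put $\Lambda=\mathbb Z_\ell\Gamma$ and $H_\ell=H\otimes\mathbb Z_\ell$, and let $S$ be a positive module given by Lemma 4.2.

Since $\ell\nmid|\Gamma|$ and $S$ is absolutely simple, $S$ belongs to a block $e\Lambda\cong M_9(\mathbb Z_\ell)$, where $e$ is a central idempotent (see [Se, §15.5]). The block of $S^\vee$ is $\bar e\Lambda$. We have $e\bar e=0$ because $S\not\cong S^\vee$, and $\varepsilon(e)=0$ because $S$ is nontrivial. Let $f\in e\Lambda$ be the matrix unit $E_{11}$, so that $\Lambda f/\ell\Lambda f\cong S$.

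The map $H_\ell\to H_1(\widehat F;\mathbb F_\ell)$ is onto and preserves intersection numbers modulo $\ell$. The intersection form of $\widehat F$ is nondegenerate, and $eH_1(\widehat F;\mathbb F_\ell)\neq0$. So there are $x_0\in eH_\ell$ and $y_0\in H_\ell$ with $x_0\cdot y_0\not\equiv0\pmod\ell$.

Then $\lambda(x_0,y_0)\in e\Lambda$ is a matrix that is nonzero modulo $\ell$, so one of its entries is a unit. Hence there are $\alpha,\beta\in e\Lambda$ with $\alpha\lambda(x_0,y_0)\beta=f$. Put
$$x=(\ell-1)\alpha x_0\in eH_\ell,\qquad y=\bar\beta y_0\in\bar eH_\ell,\qquad c=(\ell-1)f.$$
By (4), $\lambda(x,y)=c$. Also $\lambda(x,x)=\lambda(y,y)=0$, because $e\bar e=0$. Therefore
$$\lambda(x+y,x+y)=c-\bar c.$$
So the pair $(u,A)=(x+y,\,1+c)$ solves (5) over $\mathbb Z_\ell$. Since $1+c=(1-f)+\ell f$, we have
$$\Lambda/\Lambda(1+c)\cong\Lambda f/\ell\Lambda f\cong S.\tag{6}$$

**Step 2: an integral solution.** Let $m=\ell^2\prod_{\ell'\in T\setminus\{\ell\}}\ell'$. Define $u^\circ\in H/mH$ and $A^\circ\in(\mathbb Z/m)\Gamma$ by
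$$(u^\circ,A^\circ)\equiv(x+y,\,1+c)\pmod{\ell^2},\qquad(u^\circ,A^\circ)\equiv(0,1)\pmod{m/\ell^2}.$$
This pair solves (5) modulo $m$.

Let $\theta=\sum_{h\in\Gamma}(1-h)$. The element $\sum_hh$ annihilates $e$ and $\bar e$, so $\theta u^\circ=|\Gamma|u^\circ$. Since $|\Gamma|$ is invertible modulo $m$, the class $u^\circ$ has a lift $u\in\theta^kH$.

The group $\Gamma$ acts on $H=R/[R,R]$ by conjugation. So $\theta$ carries the image of $R\cap\gamma_j\pi$ into the image of $R\cap\gamma_{j+1}\pi$. It follows that $u$ is represented by some $w\in R\cap\gamma_{k+1}\pi$.

Choose integers $A_h\equiv A_h^\circ\pmod m$ for $h\in\Gamma^+$. Since $\overline{\lambda(u,u)}=-\lambda(u,u)$, they extend to a unique $A\in\mathbb Z\Gamma$ satisfying (5). By uniqueness modulo $m$, we have $A\equiv A^\circ\pmod m$.

**Step 3: the module.** Lemma 4.1 gives $M\in\mathcal H_{g,n}[k]$ with $B=B(M)\cong\mathbb Z\Gamma/\mathbb Z\Gamma A$. For $\ell'\in T\setminus\{\ell\}$ we have $A\equiv1\pmod{\ell'}$, so $B/\ell'B=0$.

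By (6), $B/\ell^2B\cong S$. This module is killed by $\ell$, so $\ell B=\ell^2B$. Since $B$ is finite, its $\ell$-primary part is killed by $\ell$ and is isomorphic to $S$. ∎

### 4.3. Proof of Theorem A for $(g,n)\neq(1,0)$

We choose primes $\ell_1<\ell_2<\cdots$ in $\mathcal P$ inductively, starting from any $\ell_1$. Given $\ell_1,\dots,\ell_k$, Proposition 4.3 provides homology cylinders $M_{k,1},\dots,M_{k,k}\in\mathcal H_{g,n}[k]$ with
$$\Phi_{\ell_i}(M_{k,j})=\delta_{ij}\qquad(i,j\le k).$$
Then choose $\ell_{k+1}>\ell_k$ dividing none of the integers $|B(M_{k',j})|$ with $j\le k'\le k$.

Only finitely many $\Phi_\ell$ are nonzero on any one homology cylinder. So $\Phi=(\Phi_{\ell_i})_{i\geq1}$ is a homomorphism $\mathcal H_{g,n}\to\mathbb Z^\infty$, and it vanishes on the mapping class group. By construction, $\Phi(M_{k,j})$ is the $j$th basis vector for every $k\ge j$. Hence $\Phi$ is surjective on every term of the Johnson filtration. ∎

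## 5. Higher homology

We use abelian cycles, in the following form.

**Observation 5.1.** Let $\Psi:\mathcal G\to L$ be a homomorphism to a countable torsion-free abelian group. If $M_1,\dots,M_q\in\mathcal G$ commute, they define a map $\mathbb Z^q\to\mathcal G$. So the image of
$$\Psi_*:H_q(\mathcal G)\to H_q(L)=\textstyle\bigwedge^qL$$
contains $\Psi(M_1)\wedge\dots\wedge\Psi(M_q)$. If $L$ is free and this image has infinite rank, then the image is isomorphic to $\mathbb Z^\infty$ and splits off from $H_q(\mathcal G)$.

Let $P\subset\Sigma$ be a connected subsurface such that $\pi_1P$ is a retract of $\pi$. Then $\Gamma(P)$ is a retract of $\Gamma(\Sigma)$. A homology cylinder $M$ over $P$ extends, by a product over the complement of $P$, to a homology cylinder $M^\Sigma$ over $\Sigma$. The preimage of $M$ in the cover of $M^\Sigma$ is $\Gamma(\Sigma)\times_{\Gamma(P)}\widetilde M$. By excision,
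$$B(M^\Sigma)\cong\operatorname{Ind}_{\Gamma(P)}^{\Gamma(\Sigma)}B(M).\tag{7}$$

We now define a variant of $\nu_\ell$ that is adapted to induction. For a finite $\Gamma$-module $B$, let
$$\operatorname{gr}_\ell B=\bigoplus_{i\ge0}\ell^iB/\ell^{i+1}B.$$
Since $\mathbb F_\ell\Gamma$ is semisimple, this is the direct sum of the composition factors of $B$ of characteristic $\ell$. For any homomorphism $\phi:\Gamma\to G_\ell$, put
$$d_\ell(B,\phi)=\dim\operatorname{Hom}_\Gamma(\operatorname{gr}_\ell B,V_\phi)-\dim\operatorname{Hom}_\Gamma(\operatorname{gr}_\ell B,V_\phi^\vee).$$
Let $\psi_\ell(B)$ be the average of $d_\ell(B,\phi)$ over all $\phi\in\operatorname{Hom}(\Gamma,G_\ell)$.

Properties (W1) and (W2) are clear. Property (W3) follows from the equality $\dim\operatorname{Hom}_\Gamma(U^\vee,U')=\dim\operatorname{Hom}_\Gamma(U,U'^\vee)$ for semisimple modules. We obtain homomorphisms $\Psi_\ell(M)=\psi_\ell(B(M))$.

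For a fixed surface, each $\Psi_\ell$ has bounded denominators. Also $\Psi_\ell(M)=0$ unless $\ell$ divides $|B(M)|$. So $\Psi=(\Psi_\ell)_{\ell\in\mathcal P}$ takes values in a free abelian subgroup of $\bigoplus_{\mathcal P}\mathbb Q$.

By (7) and Frobenius reciprocity,
$$\Psi_\ell(M^\Sigma)=\frac1{|\operatorname{Hom}(\Gamma(\Sigma),G_\ell)|}\sum_{\phi:\Gamma(\Sigma)\to G_\ell}d_\ell\big(B(M),\phi|_{\Gamma(P)}\big).\tag{8}$$

**Lemma 5.2.** *If the $\ell$-primary part of $B(M)$ is an $\ell$-positive module $S$, then $\Psi_\ell(M^\Sigma)>0$.*

*Proof.* Suppose that $\operatorname{Hom}_{\Gamma(P)}(S,V_{\phi_0}^\vee)\ne0$ for some $\phi_0:\Gamma(P)\to G$. Then $S\cong V_{\phi_0}^\vee$, since $S$ is simple and the dimensions agree. The image of $\Gamma(P)$ in $GL(S)$ has order $|G|$, so $\phi_0$ is onto. Thus $S$ is negative as well as positive, which is impossible. Hence every term in (8) is nonnegative.

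The surjection $\Gamma(P)\to G$ that defines $S$ extends to $\Gamma(\Sigma)$ by the retraction. The corresponding term is $1$. ∎

**Proof of Theorem C(1).** Take a cycle with $2g-2$ vertices and add edges forming a perfect matching. For $g=2$ this is the theta graph. The resulting trivalent graph has no loops, and it stays connected when any one vertex is deleted. It is the dual graph of a pants decomposition of $\Sigma_{g,0}$.

Shrink the pants slightly to get disjoint subsurfaces $P_1,\dots,P_{2g-2}$. The complement of each $P_j$ is connected and has three boundary circles. Pinching off its handles and folding it onto $P_j$ gives a retraction $\Sigma_{g,0}\to P_j$. Remove $n$ discs away from all the $P_j$. Then each $P_j$ is a retract of $\Sigma=\Sigma_{g,n}$.

Fix a finite set $T\subset\mathcal P$. Put $\Psi_T=(\Psi_\ell)_{\ell\in T}$, and let $(\mathbf e_\ell)$ be the standard basis of $\mathbb Q^T$. Apply Proposition 4.3 to $P_j$, and then use (8) and Lemma 5.2. For each $j$ and each $\ell\in T$, we obtain $N_{j,\ell}\in\mathcal H_{g,n}$, supported over $P_j$, such that $\Psi_T(N_{j,\ell})$ is a positive multiple of $\mathbf e_\ell$.

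Homology cylinders supported over disjoint subsurfaces commute. For $q\le2g-2$ and distinct $\ell_1,\dots,\ell_q\in T$, apply Observation 5.1 to $N_{1,\ell_1},\dots,N_{q,\ell_q}$. It shows that
$$(\Psi_T)_*:H_q(\mathcal H_{g,n};\mathbb Q)\to\textstyle\bigwedge^q\mathbb Q^T\tag{9}$$
is surjective. Since $T$ is arbitrary, $\Psi_*$ has image of infinite rank. The last part of Observation 5.1 completes the proof. ∎

**Proof of Theorem C(2).** Take $P=\Sigma_{g,1}\subset\Sigma=\Sigma_{g+1,1}$. By Lemma 3.1(a), the restriction map
$$\operatorname{Hom}(\Gamma(\Sigma),G)\to\operatorname{Hom}(\Gamma(P),G)$$
is the projection $G^{2g+2}\to G^{2g}$. Its fibres all have the same size, so (8) gives $\Psi_\ell(M^\Sigma)=\Psi_\ell(M)$.

Thus each $\Psi_\ell$ is defined on $\mathcal H_{\infty,1}$. For $n=1$ and $g$ large, the surjection (9) therefore factors through $H_q(\mathcal H_{\infty,1};\mathbb Q)$. Since $T$ is arbitrary, this space is infinite-dimensional. ∎

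## 6. Genus one

It remains to prove Theorem A for the torus $\mathbb T=\Sigma_{1,0}$, and Theorem C(3).

### 6.1. Signature defects

Fix a prime $p$. A *character* of a space $Y$ will mean a homomorphism from $H_1(Y)$ to the group of complex $p$th roots of unity. We use the classical signature defect $\sigma(Y,\chi)\in\frac1p\mathbb Z$ of a closed oriented 3-manifold $Y$ with a character $\chi$. It has the following properties; see [CG], and [Wa, §14B] for the topological category.

* It is additive under disjoint union and changes sign with the orientation.
* If $\chi$ is a character of a compact oriented topological 4-manifold $X$, then $\sigma(\partial X,\chi)=\operatorname{sign}_\chi X-\operatorname{sign}X$. Here $\operatorname{sign}_\chi$ is the signature with twisted coefficients $\mathbb C_\chi$.
* If $S^3_0(J)$ is the zero surgery on a knot $J$ with meridian $\mu$, then $\sigma(S^3_0(J),\chi)$ is the Levine–Tristram signature $\sigma_J(\chi(\mu))$, up to a universal sign.

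Suppose that a compact 3-manifold $Z$ is embedded in closed oriented 3-manifolds $Y_1$ and $Y_2$, with opposite orientations. Then
$$X=(Y_1\times I)\cup_{Z\times1}(Y_2\times I)$$
is a cobordism from $Y_1\sqcup Y_2$ to $Y_3=(Y_1\setminus\operatorname{int}Z)\cup(Y_2\setminus\operatorname{int}Z)$.

Let $\chi$ be a character of $X$. Assume that $H_1(Z)\to H_1(Y_1)\oplus H_1(Y_2)$ is injective with coefficients in both $\mathbb C$ and $\mathbb C_\chi$. By Mayer–Vietoris, $H_2(X)$ then comes from $\partial X$ for both coefficient systems. So both signatures of $X$ vanish, and
$$\sigma(Y_3,\chi)=\sigma(Y_1,\chi)+\sigma(Y_2,\chi).\tag{10}$$

### 6.2. The homomorphisms

Let $\mathcal I$ be the kernel of the action of $\mathcal H_{1,0}$ on $H_1(\mathbb T)$. Then $\mathcal I=\mathcal H_{1,0}[k]$ for every $k\ge1$. Moreover $\mathcal H_{1,0}=\mathcal I\rtimes SL_2(\mathbb Z)$, where the second factor is the mapping class group.

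For a homology cylinder $M$ acting trivially on $H_1(\mathbb T)$, let $C_M$ be the closed manifold obtained by identifying $i_+(x)$ with $i_-(x)$ for all $x$. Then $H_1(C_M)\cong H_1(\mathbb T)\oplus\mathbb Z$. Define
$$s_p(M)=p\sum_\chi\sigma(C_M,\chi)\in\mathbb Z,$$
where $\chi$ runs over the characters of $C_M$ that are nontrivial on $\mathbb T$.

**Lemma 6.1.** *The function $s_p$ is a homomorphism on $\mathcal I$. It extends to a homomorphism $\mathcal H_{1,0}\to\mathbb Z$ that vanishes on $SL_2(\mathbb Z)$.*

*Proof.* Let $W$ be a homology cobordism between $M$ and $N$. Glue together bicollar neighbourhoods of $\Sigma_+$ and $\Sigma_-$ in $\partial W$. The result is a homology cobordism $X$ between $C_M$ and $C_N$, which identifies their characters. By Lemma 2.1(b), $H_*(X,C_M;\mathbb C_\chi)=0$ for every character $\chi$. So all the signatures of $X$ vanish, and $s_p(M)=s_p(N)$.

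For additivity, apply the construction of §6.1 with $Y_1=C_M$, $Y_2=C_N$ and $Z$ a bicollar of $\mathbb T$, so that $Y_3=C_{M\cdot N}$. If $\chi$ is nontrivial on $\mathbb T$, then $H_*(\mathbb T;\mathbb C_\chi)=0$. Also $H_1(\mathbb T;\mathbb C)$ injects into $H_1(C_M;\mathbb C)$. So (10) applies.

For this cobordism $X$ we have $H_1(X)\cong H_1(\mathbb T)\oplus\mathbb Z^2$. The three groups $H_1(Y_i)$ embed as the subgroups containing $H_1(\mathbb T)$ that correspond to the primitive vectors $(1,0)$, $(0,1)$ and $(1,1)$ of $\mathbb Z^2$. So each character of each $Y_i$ has exactly $p$ extensions to $X$. Summing (10) over the characters of $X$ that are nontrivial on $\mathbb T$ gives $s_p(M\cdot N)=s_p(M)+s_p(N)$.

Conjugating $M$ by a mapping class does not change the oriented pair $(C_M,\mathbb T)$. So $s_p$ is invariant under $SL_2(\mathbb Z)$, and it extends to the semidirect product as claimed. ∎

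### 6.3. Independence

Fix a nonseparating simple closed curve $\eta\subset\Sigma_{1,n}$. For a knot $J\subset S^3$, remove a tubular neighbourhood of $\eta\times\frac12$ from $\Sigma_{1,n}\times I$. Glue in the exterior of $J$, matching its longitude with the meridian of $\eta$ and its meridian with the longitude of $\eta$. The result is a homology cylinder $M(J)$ that acts trivially on homology.

The elements $M(J)$ commute with one another, because they can be built along disjoint parallel copies of $\eta$. The homomorphism $\mathcal H_{1,n}\to\mathcal H_{1,0}$ given by capping the boundary carries $M(J)$ to the corresponding element over $\mathbb T$.

To compute $s_p(M(J))$, apply §6.1 with $Y_1=\mathbb T\times S^1$ and $Y_2=S^3_0(J)$. Let $Z$ be a neighbourhood of $\eta$ in $Y_1$, identified with the surgery solid torus in $Y_2$. Then $Y_3=C_{M(J)}$, and the characters of $X$, $Y_1$ and $Y_3$ correspond bijectively.

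If $\chi(\eta)\ne1$, then $H_1(Z;\mathbb C_\chi)=0$. If $\chi(\eta)=1$, then $\chi$ is trivial on $Y_2$, and $H_1(Z;\mathbb C)\to H_1(Y_2;\mathbb C)$ is injective. So (10) applies to every character.

Each $p$th root of unity $z\ne1$ is the value $\chi(\eta)$ of exactly $p^2$ characters. Since $s_p$ vanishes on the product cylinder and $\sigma_J(1)=0$, we get, with a universal sign,
$$s_p(M(J))=\pm p^3\sum_{z^p=1,\ z\ne1}\sigma_J(z).\tag{11}$$

For $m\ge1$, let $J_m$ be a knot with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&m\end{smallmatrix}\right)$. For $z\neq1$ on the unit circle, its Levine–Tristram form is
$$\begin{pmatrix}|1-z|^2&1-z\\1-\bar z&m|1-z|^2\end{pmatrix}.$$
The signature is $2$ if $m|1-z|^2>1$, and it is $0$ if $m|1-z|^2<1$.

Put $m_1=1$. Inductively choose a prime $p_i$ and then an integer $m_{i+1}$ such that
$$m_i<\big|1-e^{2\pi\sqrt{-1}/p_i}\big|^{-2}<m_{i+1}.$$
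Let $D_i=M(J_{m_{i+1}})\,M(J_{m_i})^{-1}$. By (11),
$$s_{p_j}(D_i)=0\quad(j<i),\qquad s_{p_i}(D_i)\ne0.$$
So the homomorphism $s=(s_{p_i})_i:\mathcal H_{1,0}\to\prod_i\mathbb Z$ sends the $D_i$ to linearly independent elements.

The group $\mathcal H_{1,0}$ is countable, and every countable subgroup of $\prod_i\mathbb Z$ is free by Specker's theorem [Sp]. Therefore $s(\mathcal H_{1,0})=s(\mathcal I)\cong\mathbb Z^\infty$. This completes the proof of Theorem A.

Finally, the $D_i$ lift to commuting elements of $\mathcal H_{1,n}$. Observation 5.1, applied to the composite $\mathcal H_{1,n}\to\mathcal H_{1,0}\to s(\mathcal H_{1,0})$, gives Theorem C(3). ∎
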